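\documentclass[oneside,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{claim}{Claim}[section]
\newtheorem{prop}[claim]{Proposition}
\numberwithin{equation}{section}
\newcommand{\parbf}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\parit}[1]{\medskip\noindent\textit{#1}}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\MCP}{\mathrm{MCP}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{Measure contraction meets Lott--Villani--Sturm\\ in Finsler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For non-collapsed spaces, the measure contraction property implies the curvature-dimension condition if the tangent norms are smooth and uniformly elliptic.
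No regularity is required in the base point.
For general norms the implication is false.
\end{abstract}

\section*{Introduction}

Fix an integer $n\ge2$.
A space will be called a \emph{non-collapsed $\MCP(K,n)$-space} if it has the measure contraction property $\MCP(K,n)$ with respect to its $n$-dimensional Hausdorff measure.
By a recent theorem of S.~Li \cite{SLi}, such a space is rectifiable, so its tangent cone at almost every point $x$ is a normed space $T_x$.
Call the space \emph{Minkowskian} if for every bounded set there is $\Lambda$ such that, at almost every point $x$ of this set, the function $Q_x(v)=\tfrac12\|v\|^2$ on $T_x$ is $C^2$ away from the origin and
\[\Lambda^{-1}\|w\|^2\le D^2Q_x(v)(w,w)\le\Lambda\|w\|^2\qquad\text{for all $v\ne0$ and all $w$.}\]
The dependence of the norm on $x$ is merely measurable.

\parbf{Main theorem.}
{\itshape
\begin{enumerate}
\item[(a)] Every Minkowskian non-collapsed $\MCP(K,n)$-space is essentially nonbranching and satisfies $\CD(K,n)$.
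\item[(b)] There is a non-collapsed $\MCP(0,3)$-space which does not satisfy $\CD(0,N)$ for any $N\le\infty$.
\end{enumerate}}

Recall that $\CD(K,n)$ always implies $\MCP(K,n)$ \cite{rajala}.
The converse fails in the Heisenberg group \cite{juillet} and in the examples of \cite{KR}, but those spaces are collapsed.
For smooth metrics it can be read off from the Jacobi equation; compare \cite{ohta,ohta-finsler}.
Petrunin proved $\CD(0,n)$ for nonnegatively curved Alexandrov spaces \cite{petrunin} (see \cite{ZZ} for other curvature bounds), using DC-calculus and the second variation formula.
Neither tool is available here.
The earlier results on singular non-collapsed $\MCP$-spaces that I know of concern rectifiability \cite{MMR,SLi}, or assume in addition a sectional-type curvature bound \cite{KS,FT}.

A Busemann concave space with nontrivial $n$-dimensional Hausdorff measure is a non-collapsed $\MCP(0,n)$-space \cite[2.23]{kell}.
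Han and Yin ask whether it satisfies $\CD(0,n)$ \cite[Problem 7.2]{HY}.
By (a), \emph{the answer is yes if the space is Minkowskian}.

\parbf{About the proof.}
The key idea is taken from \cite{petrunin}.
An optimal transport is described by two opposite Hamilton--Jacobi shifts $\psi_t$ and $\phi_t$.
Both have Laplacians bounded above, and the two Laplacians cancel on the set swept out by the transport.
It remains to bound the Jacobians of the transport from time $t$ to times $1$ and $0$ in terms of these Laplacians.

Here is the model problem.
Given a smooth function $u$ on $\RR^n$, suppose that $F_y=u+\tfrac12|\cdot-y|^2$ has a minimum at $x$.
Then $y=x+\nabla u(x)$, and the Jacobian of $x\mapsto y$ is at most $(1+\Delta u/n)^n$.
This is the Alexandrov--Bakelman--Pucci estimate (see \cite{cabre,WZ} for manifolds).
Its usual proof needs the Hessian of $u$.

Instead, one can count in two ways the pairs $(z,y)$ with small $|\nabla F_y(z)|$.
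For fixed $z$ there are few such $y$, by Bishop's inequality.
For fixed $y$ there are many such $z$, because a function with Laplacian bounded above cannot leave its minimum quickly.
If the counting is done with Gaussian weights, then the constants match exactly; the computation is similar to Stam's inequality between entropy and Fisher information \cite{stam}.
Only first derivatives are involved, and so the argument survives in our setting.

\parbf{Remark.}
The example in (b) is a domain in $\ell^\infty_3$; as in \cite{KR,rajala-local}, it exploits branching of geodesics.
I do not know what happens for strictly convex norms which are not Minkowskian.
In particular, the question of Han and Yin remains open for such norms.

\section{Preliminaries}

\parbf{Prerequisite.}
I use basic optimal transport \cite{villani}, differentiation on rectifiable metric spaces \cite{kirchheim}, and Moser's iteration \cite[Chapter 8]{BB}.

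\parbf{What needs to be proved.}
All spaces are complete, separable and geodesic.
The Hausdorff measure is denoted by $\vol$; it is locally finite and has full support.
Write $|x-y|$ for the distance, $B_r(x)$ for balls, and set $c_y(x)=\tfrac12|x-y|^2$.
A \emph{geodesic path} is a constant-speed minimizing geodesic defined on $[0,1]$, and $e_t(\gamma)=\gamma(t)$.

Let $\kappa=K/(n-1)$, and let $\mathrm{sn}$ solve $\mathrm{sn}''+\kappa\,\mathrm{sn}=0$, $\mathrm{sn}(0)=0$, $\mathrm{sn}'(0)=1$.
Set
\begin{align*}
J(d)&=(\mathrm{sn}(d)/d)^{n-1}=1-\tfrac K6d^2+O(d^4),\\
L(d)&=n+d\,J'(d)/J(d)=n-\tfrac K3d^2+O(d^4),
\end{align*}
and $\vol_p=\vol/J(|p-\cdot|)$.
Ohta's condition $\MCP(K,n)$ \cite{ohta} says the following.
For every ball $B=B_R(p)$, with $R<\pi/\sqrt\kappa$ if $K>0$, there is a measure $\Pi$ on geodesic paths starting at $p$ such that
\begin{equation}\label{mcp}
e_1\#\Pi=\vol_p|_B,\qquad e_t\#\Pi\le t^{-n}\vol_p\quad\text{for }0<t\le1.
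\end{equation}
It implies $\MCP(K',n)$ for $K'<K$, as well as the Bishop--Gromov inequality.
In particular, the space is proper.

Let $\tau^{(t)}_{K,N}(\ell)=t\,(J(t\ell)/J(\ell))^{1/N}$, where $J$ is taken for the parameters $K$ and $N$.
The condition $\CD(K,n)$ \cite{LV,sturm} requires that any two absolutely continuous probability measures with finite second moments be joined by an optimal measure $\Pi$ on geodesic paths such that $e_t\#\Pi=\rho_t\vol$ and
\begin{equation}\label{cd}
\int\rho_t^{1-\frac1N}\vol\ge
\int\Bigl[\tau^{(1-t)}_{K,N}(\ell)\,\rho_0(\gamma(0))^{-\frac1N}+\tau^{(t)}_{K,N}(\ell)\,\rho_1(\gamma(1))^{-\frac1N}\Bigr]\Pi
\end{equation}
for all $t$ and all $N\ge n$; here $\ell$ is the length of $\gamma$.
Two known results will be used.
\begin{itemize}
\item If, for some $K'$, the entropy $\Ent(\rho\vol)=\int\rho\log\rho\,\vol$ is $K'$-convex along \emph{every} Wasserstein geodesic, then the space is essentially nonbranching \cite{RS}.
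\item An essentially nonbranching geodesic space satisfies $\CD(K,n)$ if every point has a neighborhood such that \eqref{cd} holds for end measures supported in it (\cite{CM}, and \cite{ZLi} for infinite volume).
\end{itemize}

Until Section~\ref{sec:example}, $X$ is a Minkowskian non-collapsed $\MCP(K,n)$-space and $\Omega\subset X$ is a bounded open set.
If $K>0$, assume that $\diam\Omega<\pi/(2\sqrt\kappa)$.
The letters $C$ and $c$ denote positive constants; they may depend on $\Omega$ and on the functions that have been fixed, but not on points of $\Omega$.

\parbf{Calculus.}
The upper density of a locally finite Hausdorff measure is at most $1$ almost everywhere.
So $X$ is $n$-rectifiable by \cite{SLi}, which says that an $\MCP(K,n)$-space with finite upper $n$-density is $n$-rectifiable.
Together with the Bishop--Gromov inequality, the density bound also gives
\begin{equation}\label{ahlfors}
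c\,r^n\le\vol B_r(x)\le C r^n\qquad\text{for $x\in\Omega$ and $r\le1$.}
\end{equation}

Up to a null set, $X$ is a disjoint union of countably many Borel \emph{charts}.
Each chart comes with a Lipschitz map $\iota\colon X\to\RR^n$ which is bi-Lipschitz on it.
Set $\iota_x=\iota-\iota(x)$.
By \cite{kirchheim} and \eqref{ahlfors}, for almost every $x$ in the chart there is a norm on $T_x=\RR^n$ such that, as $r\to0$:
\begin{itemize}
\item $\|\iota_xz-\iota_xz'\|=|z-z'|+o(r)$ for $z,z'\in B_r(x)$;
\item for each $R$, the push-forward of $r^{-n}\vol|_{B_{Rr}(x)}$ by $\iota_x/r$ converges weakly to the Hausdorff measure $dv$ on the $R$-ball in $T_x$.
\end{itemize}
Only such points $x$ will be used as base points for differentiation.

A locally Lipschitz function $f$ is differentiable almost everywhere; that is,
$f(z)=f(x)+d_xf(\iota_xz)+o(|x-z|)$.
Moreover, $\|d_xf\|$ is the pointwise Lipschitz constant of $f$ at $x$.
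The gradient $\nabla f$ is the vector defined by $DQ_x(\nabla f)=d_xf$.
It is homogeneous, but not additive, in $f$.

Suppose $f$ is differentiable at $x$, and $s>0$. Then
\begin{equation}\label{touch}
\text{$f+c_y/s$ has a local minimum at $x$}\quad\Longrightarrow\quad\|\nabla f(x)\|=|x-y|/s.
\end{equation}
Indeed, $f$ decreases at rate at most $|x-y|/s$ in every direction, and it increases at least at this rate along a geodesic to $y$.

A local Poincar\'e inequality holds.
Namely, for $y\in B=B_r(x)$, \eqref{mcp} gives
\[\int_B|f-f(y)|\vol\le Cr\int_0^1t^{-n}\int_{B_{2tr}(y)}\|df\|\vol\,dt.\]
Integrating in $y$ and using \eqref{ahlfors}, we get
\begin{equation}\label{poincare}
\fint_B\fint_B|f(z)-f(y)|\le Cr\fint_{B_{3r}(x)}\|df\|.
\end{equation}

If $c_y$ is differentiable at $x$, set $\log_xy=-\nabla c_y(x)$.
By Fubini's theorem, for almost every $x$ this vector is defined for almost every $y$.

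\begin{claim}\label{bishop}
If $\log_xy$ is defined, then $\iota_x\gamma(t)/t\to\log_xy$ as $t\to0$ for every geodesic path $\gamma$ from $x$ to $y$.
Further, for almost every $x\in\Omega$ and every Borel function $h\ge0$ on $T_x$,
\[\int_\Omega h(\log_xy)\,dy\le\int_{\|v\|\le\diam\Omega}h(v)\,J(\|v\|)\,dv.\]
\end{claim}

\begin{proof}
Any partial limit $v$ of $\iota_x\gamma(t)/t$ satisfies $\|v\|=|x-y|$ and $d_xc_y(v)=-|x-y|^2$.
Since $\|d_xc_y\|\le|x-y|$ and the norm is strictly convex, $v=-\nabla c_y(x)$.

Take $\Pi$ as in \eqref{mcp} for $B_R(x)$, where $R=\diam\Omega$.
For bounded continuous $h\ge0$,
\begin{align*}
\int_{B_R(x)}h(\log_xy)\vol_x
&=\lim_{t\to0}\int h(\iota_x\gamma(t)/t)\,\Pi\\
&\le\lim_{t\to0}t^{-n}\int_{B_{tR}(x)}h(\iota_x/t)\vol_x
=\int_{\|v\|\le R}h\,dv.
\end{align*}
So the push-forward of $\vol_x$ by $\log_x$ is at most $dv$.
Since $\|\log_xy\|=|x-y|$, the claim follows.
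\end{proof}

\parbf{Laplacians.}
For a locally bounded vector field $W$, define $\Div W$ by
\[\int h\,\Div W=-\int dh(W)\vol,\]
where $h$ is Lipschitz with compact support.
Set $\Delta f=\Div\nabla f$.
If $\Div W\le C\vol$, then $\Div W$ is a signed Radon measure with nonpositive singular part, and its local mass is controlled by $C$ and $\sup\|W\|$.

The first part of the next claim is the usual Laplacian comparison; compare \cite{KS,gigli}.

\begin{claim}\label{lap}
\textup{(i)} If $y\in\Omega$, then $\Delta c_y\le L(|y-\cdot|)\vol$ in $\Omega$.

\textup{(ii)} Let $\psi$ be a continuous function on a compact set $S\subset\Omega$, and let $t>0$.
Then its Hamilton--Jacobi shift $\psi_t=\min_{x\in S}\{\psi(x)+c_x/t\}$ satisfies $\Delta\psi_t\le C\vol$ in $\Omega$.
\end{claim}

\begin{proof}
(i) Take $\Pi$ as in \eqref{mcp} for a ball centered at $y$ that contains $\Omega$, and a test function $h\ge0$.
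Then $\int h(\gamma(t))\,\Pi\le t^{-n}\int h\vol_y$, with equality at $t=1$.
Differentiating at $t=1$ with the help of \ref{bishop}, we get
\[-\int dh(\nabla c_y)\vol_y\le n\int h\vol_y.\]
Now replace $h$ by $h\cdot J(|y-\cdot|)$.

(ii) First, if $\Delta f_1\le C\vol$ and $\Delta f_2\le C\vol$, then $\Delta\min\{f_1,f_2\}\le C\vol$.
To see this, let $\theta$ be $(f_2-f_1)/\delta$ truncated to $[0,1]$.
Test the two inequalities with $h\theta$ and $h(1-\theta)$ and add.
The term $h\,d\theta(\nabla f_2-\nabla f_1)$ is nonnegative and can be dropped; then let $\delta\to0$.

Thus $\Delta f_k\le C\vol$, where $f_k$ is the minimum over the first $k$ points of a dense sequence in $S$.
Clearly $f_k\to\psi_t$ uniformly in $\Omega$.
Partial limits of minimizers for $f_k(z)$ are minimizers for $\psi_t(z)$.
So \eqref{touch}, applied to $-f_k$ and $-\psi_t$, gives $\|\nabla f_k\|\to\|\nabla\psi_t\|$ almost everywhere.
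The measures $\Delta f_k$ have locally bounded mass; hence $\int h\,d(\psi_t-f_k)(\nabla f_k)\vol\to0$ for any test function $h\ge0$.
It follows that
\[\int h\cdot\bigl[\tfrac12\|\nabla\psi_t\|^2+\tfrac12\|\nabla f_k\|^2-d\psi_t(\nabla f_k)\bigr]\vol\to0.\]
The bracket is at least $\|\nabla f_k-\nabla\psi_t\|^2/2\Lambda$.
Therefore the gradients converge in $L^2_{\mathrm{loc}}$, and the bound passes to the limit.
\end{proof}

Given Lipschitz functions $f_1$ and $f_2$ on $\Omega$, set
\[F=f_1+f_2,\qquad W=\nabla f_1+\nabla f_2,\qquad P=dF(W).\]
Then $\Div W=\Delta f_1+\Delta f_2$.
Since $dF=DQ_z(\nabla f_1)-DQ_z(\nabla f_1-W)$, at almost every point $z$ we have
\begin{equation}\label{secant}
dF=g_z(W,\cdot),\qquad\text{where}\quad g_z=\int_0^1D^2Q_z(\nabla f_1-\theta W)\,d\theta.
\end{equation}
In particular, $P$, $\|W\|^2$ and $\|dF\|^2$ are comparable, with constants depending only on $\Lambda$.

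\begin{claim}\label{moser}
Suppose $F\ge0$ and $\Div W\le a\vol$ in $\Omega$, where $a>0$ is a constant.
There are $q>1$ and $C$, depending only on $\Omega$, such that if $F(x)=0$, then for all small $r$
\[\fint_{B_r(x)}\bigl[(F/r^2)^q+(\|W\|/r)^q\bigr]\le(Ca)^q.\]
\end{claim}

\begin{proof}
Set $v=F+ar^2$, so $a\le v/r^2$.
Testing with $\chi^2v^{-\beta}$, where $\chi$ is a cutoff function and $\beta>0$, we get
\begin{equation}\label{cacc}
\int\chi^2v^{-1-\beta}\|dv\|^2\le C(1+\beta^{-2})\int\bigl(\|d\chi\|^2+\chi^2r^{-2}\bigr)v^{1-\beta}.
\end{equation}
Moser's proof of the weak Harnack inequality uses only \eqref{cacc} together with \eqref{ahlfors} and \eqref{poincare} on small balls near $x$; see \cite[Chapter 8]{BB}, and \cite[8.18]{GT} for the lower order term.
For some $p>1$ it gives
\[\Bigl(\fint_{B_{2r}(x)}v^p\Bigr)^{1/p}\le C\inf_{B_r(x)}v=Car^2.\]
Choose $q>1$ and $0<\beta<1$ such that $(1+\beta)q/(2-q)\le p$.
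By H\"older's inequality,
\[\fint\|dv\|^q\le\Bigl(\fint v^{-1-\beta}\|dv\|^2\Bigr)^{\frac q2}\Bigl(\fint v^{\frac{(1+\beta)q}{2-q}}\Bigr)^{1-\frac q2},\]
with averages over $B_r(x)$.
By \eqref{cacc}, the right-hand side is at most $(Car)^q$.
\end{proof}

\begin{claim}\label{cancel}
Under the assumptions of \ref{moser}, the absolutely continuous part of $\Div W$ vanishes almost everywhere on $\Gamma=\{F=0\}$.
\end{claim}

\begin{proof}
Note that $W=0$ almost everywhere on $\Gamma$.
Let $x$ be a density point of $\Gamma$ which is also a Lebesgue point of the measure $\Div W$.
Set $h=(1-|x-\cdot|/r)_+$.
By \ref{moser} and H\"older's inequality,
\[\Bigl|\int h\,\Div W\Bigr|\le\frac1r\int_{B_r(x)\setminus\Gamma}\|W\|\vol=o(r^n).\]
Since $\int h\vol\ge cr^n$, the density of $\Div W$ at $x$ is zero.
\end{proof}

\section{Games with Gibbs measures}

Fix $s>0$ and a Lipschitz function $u$ on $\Omega$ with $\Delta u\le C\vol$.
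Let $\eta$ be the density of the absolutely continuous part of $\Delta u$, so $\Delta u\le\eta\vol$ and $\eta\le C$.

Call $(x,y)\in\Omega\times\Omega$ a \emph{contact pair} if $u+c_y/s$ attains its minimum over $\Omega$ at $x$; in this case $x$ is a \emph{contact point}.
Denote by $T(E)$ the set of all $y$ that form a contact pair with a point of $E$.
For $y\in\Omega$ set
\[F_y=u+c_y/s-\inf_\Omega(u+c_y/s),\qquad W_y=\nabla u+\nabla c_y/s,\qquad P_y=dF_y(W_y).\]
By \ref{lap},
\[\Div W_y\le\eta_y\vol,\qquad\text{where}\quad\eta_y=\eta+L(|y-\cdot|)/s\le C.\]
So \ref{moser} applies to every contact pair, with uniform constants.

Call a point $x\in\Omega$ \emph{good} if the following conditions hold.
\begin{itemize}
\item $u$ is differentiable at $x$ and $\nabla u(x)\ne0$.
\item $x$ is a density point of its chart and a Lebesgue point of $\eta$. The maps $\nabla u$ and $z\mapsto Q_z\in C^2_{\mathrm{loc}}(\RR^n\setminus\{0\})$ are approximately continuous at $x$.
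\item There are fields $V_i=\nabla c_{p_i}$, $i=1,\dots,n$, which are approximately continuous at $x$, form a basis of $T_x$, and satisfy $|\Div V_i|(B_r(x))=O(r^n)$.
\end{itemize}
Almost every point with $\nabla u\ne0$ is good.
Indeed, by \ref{bishop} the map $\log_x$ sends $\vol|_\Omega$ to an absolutely continuous measure.
By Fubini's theorem, one can then choose $p_1,\dots,p_n\in\Omega$ so that the $V_i$ are linearly independent almost everywhere.
The remaining conditions follow from Lebesgue's differentiation theorem.

At a good point, consider the inner product $g=D^2Q_x(\nabla u(x))$ on $T_x$ and set
\[D(x)=(2\pi)^{-n/2}\int_{T_x}e^{-g(v,v)/2}\,dv.\]
In the next two claims the index $y$ is dropped from $F_y$, $W_y$ and $P_y$, and
\[w=\bigl(1-\tfrac{|x-\cdot|}{Mr}\bigr)_+^{2n},\]
where $M\ge2$ is large and $r$ is small.

\begin{claim}\label{partition}
Let $(x,y)$ be a contact pair with $x$ good, and let $a>\max\{0,\eta_y(x)\}$.
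Then
\[\liminf_{M\to\infty}\,\liminf_{r\to0}\ r^{-n}\int w\,e^{-F/r^2}\vol\ \ge\ D(x)\,(2\pi n/a)^{n/2}.\]
\end{claim}

\begin{proof}
For a function $h$ with compact support in $T_x$, let $h_r$ be $h(\iota_x/r)$ on $B_{Rr}(x)$ and zero elsewhere; here $R$ is fixed and sufficiently large.
Denote by $\nabla_g$ and $\Delta_g$ the Euclidean operators of $(T_x,g)$.
Let us show that for smooth $h$
\begin{equation}\label{linear}
-\int dh_r(W)\vol=\int\frac F{r^2}\,(\Delta_gh)_r\vol+o(r^n).
\end{equation}

By \ref{moser}, the averages of $(F/r^2)^q$ and $(\|W\|/r)^q$ over $B_{Rr}(x)$ stay bounded.
Call a function \emph{negligible} if it is bounded and the average of its absolute value over $B_{Rr}(x)$ tends to zero.
By H\"older's inequality, the product of a negligible function with $F/r^2$ or $\|W\|/r$ has integral $o(r^n)$ over this ball.

The indicator function of the complement of the chart is negligible.
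So are $\|W\|$, $\nabla u-\nabla u(x)$ and $V_i-V_i(x)$.
Since $\nabla u(x)\ne0$, the same holds for $g_z-g$, where $g_z$ is defined in \eqref{secant} with $f_1=u$.
Writing $\nabla_gh=\sum h^i\,V_i(x)$, we get
\[\int dh_r(W)\vol=\frac1r\sum_i\int h^i_r\,dF(V_i)\vol+o(r^n).\]
Integrate by parts:
\[-\frac1r\int h^i_r\,dF(V_i)\vol=\frac1r\int F\,h^i_r\,\Div V_i+\frac1r\int F\,dh^i_r(V_i)\vol.\]
The function $F$ is Lipschitz and its average over $B_{2Rr}(x)$ is $O(r^2)$.
Therefore $\sup_{B_{Rr}(x)}F=o(r)$, and the first term on the right is $o(r^n)$.
In the second term we may replace $V_i$ by $V_i(x)$ at the cost of $o(r^n)$.
Since $\sum_iDh^i(V_i(x))=\Delta_gh$, we obtain \eqref{linear}.

Given a sequence $r\to0$, pass to a subsequence along which the push-forwards of $r^{-n-2}F\vol|_{B_{Rr}(x)}$ by $\iota_x/r$ converge for each $R$.
We get a measure $f\ge0$ on $T_x$, and by \ref{moser} its mass in the $\rho$-ball is at most $C\rho^{n+2}$.
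If $h\ge0$, then the left-hand side of \eqref{linear} is at most
\[\int h_r\,\eta_y\vol\le r^n\Bigl(a\int h\,dv+o(1)\Bigr).\]
Thus $\Delta_gf\le a$.
So $f-\tfrac a{2n}g(v,v)$ is a superharmonic function whose value at the origin is zero.
By the mean value inequality,
\[\int p\,f\le\frac a{2n}\int p\cdot g(v,v)\,dv\]
for every continuous, compactly supported, $g$-radial probability density $p$ on $T_x$.

Apply Jensen's inequality to the measure $r^{-n}p_r\vol$, whose mass tends to $1$.
For large $M$ we get
\begin{multline*}
\liminf_{r\to0}\ \log\Bigl(r^{-n}\int we^{-F/r^2}\vol\Bigr)\\
\ge\int p\cdot\Bigl[2n\log\bigl(1-\tfrac{\|v\|}M\bigr)-\tfrac a{2n}g(v,v)-\log p\Bigr]dv.
\end{multline*}
Let $M\to\infty$, and then let $p$ approach the normalized Gaussian $e^{-a\,g(v,v)/2n}$.
The right-hand side tends to the logarithm of
\[\int e^{-a\,g(v,v)/2n}\,dv=D(x)\,(2\pi n/a)^{n/2}.\qedhere\]
\end{proof}

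For an open set $U\subset\Omega$, define
\[I_\lambda(y)=(2\pi\lambda)^{-n/2}\int_Ue^{-P_y/2\lambda}\vol,\qquad
I(y)=\liminf_{\delta\to0}\fint_0^\delta I_\lambda(y)\,d\lambda.\]

\begin{claim}\label{count}
Let $(x,y)$ be a contact pair with $x\in U$.
Then $I(y)\ge c$, where $c>0$ does not depend on $x$, $y$ and $U$.
If $x$ is good and $a>\max\{0,\eta_y(x)\}$, then
\[I(y)\ge D(x)\,(n/a)^n.\]
\end{claim}

\begin{proof}
By \ref{moser}, for small $\lambda$ we have $P\le C\lambda$ on half of the ball $B_{\sqrt\lambda}(x)$.
Together with \eqref{ahlfors}, this gives the first statement.

For the second, fix $M$ and take $r$ so small that $B_{Mr}(x)\Subset U$.
For $0<\eps\le r^2$ consider the Gibbs probability density
\[p_\eps=\frac{w\,e^{-F/\eps}}{Z_\eps},\qquad Z_\eps=\int w\,e^{-F/\eps}\vol.\]
Denote the corresponding expectation by $\EE_\eps$.
Applying \ref{moser} on $B_{\sqrt\eps}(x)$, we get $Z_\eps\ge c\,\eps^{n/2}$.

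\parit{First we estimate $\EE_\eps P$.}
Write $w=\chi^{2n}$. Then
\[\EE_\eps\frac{\|dw\|^2}{w^2}
\le\frac C{(Mr)^2}\bigl(\EE_\eps\chi^{-2n}\bigr)^{1/n}
\le\frac C{(Mr)^2}\Bigl(\frac{(Mr)^n}{\eps^{n/2}}\Bigr)^{1/n}
\le\frac C{M\eps}.\]
Test the inequality $\Div W\le\eta_y\vol$ with $p_\eps$.
For $b_\eps=\EE_\eps P/\eps$ this gives
\[b_\eps\le\EE_\eps\eta_y+\EE_\eps\frac{dw(W)}w\le\EE_\eps\eta_y+C\sqrt{b_\eps/M}.\]
Since $\eta_y\le C$, the numbers $b_\eps$ are bounded, and so $b_\eps\le\EE_\eps\eta_y+C/\sqrt M$.

The function $(\eta_y-a)_+$ is bounded, and its average over $B_{Mr}(x)$ tends to zero.
Also $p_\eps\le C\eps^{-n/2}$.
Hence $\EE_\eps(\eta_y-a)_+\to0$ as $r\to0$ with $\eps/r^2$ fixed.
By dominated convergence,
\begin{equation}\label{fisher}
\limsup_{r\to0}\fint_0^{r^2}b_\eps\,d\eps\le a+C/\sqrt M.
\end{equation}

\parit{Now we estimate $I_\lambda$.}
Put $\lambda=a\eps/n$.
By Jensen's inequality and since $w\le1$,
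\begin{align*}
\log\int_Ue^{-P/2\lambda}\vol
&\ge-\frac{\EE_\eps P}{2\lambda}-\EE_\eps\log p_\eps\\
&\ge-\frac{n\,b_\eps}{2a}+\log Z_\eps+\frac{\EE_\eps F}\eps
=-\frac{n\,b_\eps}{2a}+\frac d{d\eps}\bigl(\eps\log Z_\eps\bigr).
\end{align*}
Average this over $\eps\in(0,r^2)$; that is, over $\lambda\in(0,\delta)$ with $\delta=ar^2/n$.
Note that $\eps\log Z_\eps\to0$ as $\eps\to0$, and that the average of $\log\lambda$ is $\log\delta-1$.
Therefore
\[\fint_0^\delta\log I_\lambda\,d\lambda\ge
\frac n2\Bigl(1-\frac1a\fint_0^{r^2}b_\eps\,d\eps\Bigr)+\log\frac{Z_{r^2}}{(2\pi ar^2/n)^{n/2}}.\]
Let $r\to0$ and then $M\to\infty$.
By \eqref{fisher} and \ref{partition}, the lower limit of the right-hand side is at least $\log[D(x)(n/a)^n]$.
One more application of Jensen's inequality finishes the proof.
\end{proof}

Let $x$ be a contact point at which $u$ is differentiable, and set $d=s\|\nabla u(x)\|$.
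By \eqref{touch}, $d=|x-y|$ for every contact pair $(x,y)$.
Define
\[j(x)=J(d)^{1/n}\cdot\frac{(L(d)+s\,\eta(x))_+}n\quad\text{if }d>0,\qquad j(x)=1\quad\text{if }d=0.\]

\begin{prop}\label{abp}
For every Borel set $E$ of contact points,
\[\vol T(E)\le\int_Ej^n\vol.\]
\end{prop}

\begin{proof}
Fix $z\in\Omega$ and write $v_0=\nabla u(z)$, $v=\log_zy/s$.
Then
\[P_y(z)=\bigl(DQ_z(v_0)-DQ_z(v)\bigr)(v_0-v)\ge\|v_0-v\|^2/\Lambda.\]
So, by \ref{bishop}, for almost every $z$ the quantity
\[G_\lambda(z)=(2\pi\lambda)^{-n/2}\int_\Omega e^{-P_y(z)/2\lambda}\,dy\]
is at most $C$.
If $z$ is good, then $P_y(z)=g(v-v_0,v-v_0)+o(\|v-v_0\|^2)$.
Hence, for almost every good contact point $z$,
\[\limsup_{\lambda\to0}G_\lambda(z)\le s^n\,D(z)\,J(s\|\nabla u(z)\|).\]
By the theorems of Fatou and Fubini,
\begin{equation}\label{double}
\int_\Omega I(y)\,dy\le\int_U\limsup_{\lambda\to0}G_\lambda(z)\,dz.
\end{equation}

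The first part of \ref{count} now gives $\vol T(U)\le C\vol U$ for every open set $U$.
Thus $T$ sends null sets to null sets.
On the set $\{\nabla u=0\}$, the only partner of $x$ is $x$ itself, so there the statement is evident.

Fix $\eps>0$ and set $a(x)=(\eta(x)+L(d)/s)_++\eps$, where $d=s\|\nabla u(x)\|$.
Let $E$ be a compact set of good contact points on which $a$ and $D$ each vary by a factor of at most $1+\eps$.
Insert the second part of \ref{count} into \eqref{double} and let $U$ shrink to $E$.
We get
\[\vol T(E)\le(1+\eps)^{n+1}\int_EJ(d)\,(s\,a/n)^n\vol.\]
Up to a null set, any Borel set of good contact points is a countable disjoint union of such compact sets.
It remains to add up and let $\eps\to0$.
\end{proof}

\section{Proof of part (a)}

Let $\Pi$ be an \emph{arbitrary} optimal probability measure on geodesic paths, and set $\mu_t=e_t\#\Pi$.
Assume that $\mu_0=\rho_0\vol$ and $\mu_1=\rho_1\vol$, and that all paths in the support of $\Pi$ lie in a compact subset of $\Omega$.
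Fix $t\in(0,1)$.

\parit{First we apply \ref{abp} to two opposite shifts.}
By Kantorovich duality \cite[5.10]{villani}, there are continuous functions $\psi$ and $\phi$ on the supports of $\mu_0$ and $\mu_1$ such that
$\phi(y)-\psi(x)\le\tfrac12|x-y|^2$,
with equality for the endpoints of $\Pi$-almost every path.
As in \cite{petrunin}, consider
\[\psi_t=\min_x\bigl\{\psi(x)+c_x/t\bigr\},\qquad\phi_t=\min_y\bigl\{-\phi(y)+c_y/(1-t)\bigr\}.\]
By the triangle inequality, $\psi_t+\phi_t\ge0$, and $\mu_t$ is concentrated on the set $\Gamma$ where equality holds.
By \ref{lap}, both Laplacians are bounded above.
Let $\eta_+$ and $\eta_-$ be the densities of the absolutely continuous parts of $\Delta\psi_t$ and $\Delta\phi_t$.
By \ref{cancel},
\begin{equation}\label{sum}
\eta_++\eta_-=0\qquad\text{almost everywhere on }\Gamma.
\end{equation}

For $\Pi$-almost every $\gamma$, the function
\[\psi_t+c_{\gamma(1)}/(1-t)-\phi(\gamma(1))\]
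is at least $\psi_t+\phi_t$, and it vanishes at $\gamma(t)$.
Thus $(\gamma(t),\gamma(1))$ is a contact pair for $u=\psi_t$ and $s=1-t$.
In the same way, $(\gamma(t),\gamma(0))$ is a contact pair for $u=\phi_t$ and $s=t$.
Denote the corresponding functions $j$ by $j_+$ and $j_-$.

By \ref{abp}, for every Borel set $E$ of contact points of $\psi_t$,
\[\int_{\gamma(t)\in E}\frac\Pi{\rho_1(\gamma(1))}\le\vol T(E)\le\int_Ej_+^n\vol.\]
In particular, $\mu_t$ is absolutely continuous; write $\mu_t=\rho_t\vol$.
Let $\EE_z$ be the conditional expectation with respect to $\Pi$ given $\gamma(t)=z$.
The last inequality and its counterpart for $\phi_t$ say that
\begin{equation}\label{jac}
\EE_z\frac{\rho_t(z)}{\rho_1(\gamma(1))}\le j_+(z)^n,\qquad
\EE_z\frac{\rho_t(z)}{\rho_0(\gamma(0))}\le j_-(z)^n
\end{equation}
for $\mu_t$-almost every $z$.
In particular, $j_\pm>0$ at such points.

\parit{Next we let the Laplacians cancel.}
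By \eqref{touch}, for $\mu_t$-almost every $z$, the paths with $\gamma(t)=z$ have length $\ell=\|\nabla\psi_t(z)\|=\|\nabla\phi_t(z)\|$.
If $\ell>0$, then
\begin{align*}
n\,j_+\,J((1-t)\ell)^{-1/n}&=L((1-t)\ell)+(1-t)\,\eta_+,\\
n\,j_-\,J(t\ell)^{-1/n}&=L(t\ell)+t\,\eta_-.
\end{align*}
Add these identities with weights $t$ and $1-t$.
By \eqref{sum}, we get
\begin{equation}\label{star}
\alpha(t,\ell)\,j_++\alpha(1-t,\ell)\,j_-=1,
\end{equation}
where
\[\alpha(t,\ell)=\frac{n\,t\,J((1-t)\ell)^{-1/n}}{t\,L((1-t)\ell)+(1-t)\,L(t\ell)}.\]
If $\ell=0$, then $j_\pm=1$ and \eqref{star} holds as well.

\parit{Now we exclude branching.}
For this step we may replace $K$ by $\min\{K,0\}$, so that $\Omega$ can be any bounded open set.
For $K\le0$ we have $\log J(d)\le-Kd^2/6$ and $L(d)\le n-Kd^2/3$.
Hence
\[\log\frac{\alpha(t,\ell)}t\ge\frac{K\ell^2(1-t^2)}{6n}.\]
By concavity of the logarithm, \eqref{star} implies
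\[t\log j_+^n+(1-t)\log j_-^n\le-\tfrac K2\,t(1-t)\,\ell^2.\]
Combining this with \eqref{jac} and Jensen's inequality, we obtain
\[\Ent\mu_t\le(1-t)\Ent\mu_0+t\Ent\mu_1-\tfrac K2\,t(1-t)\int\ell^2\,\Pi.\]
The assumption of bounded support is removed by restricting $\Pi$ to the paths in a large ball and using lower semicontinuity of the entropy.
Since $\Pi$ is arbitrary, $X$ is essentially nonbranching by \cite{RS}.

\parit{Finally we check the curvature-dimension inequality.}
Return to the original $K$ and fix $K'<K$.
The functions $\alpha(t,\ell)/t$ and $\tau^{(t)}_{K',n}(\ell)/t$ are analytic in $(t,\ell^2)$ near $[0,1]\times\{0\}$, and both equal $1$ at $t=1$.
Expanding, we get
\begin{align*}
\alpha(t,\ell)/t&=1+\tfrac K{6n}(1-t^2)\,\ell^2+O((1-t)\ell^4),\\
\tau^{(t)}_{K',n}(\ell)/t&=1+\tfrac{K'}{6n}(1-t^2)\,\ell^2+O((1-t)\ell^4).
\end{align*}
So there is $\ell_0>0$ such that $\alpha(t,\ell)\ge\tau^{(t)}_{K',n}(\ell)$ for all $t$ and all $\ell\le\ell_0$.

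Suppose that $\mu_0$ and $\mu_1$ are supported in a sufficiently small ball, and let $N\ge n$.
By \cite[1.2]{sturm},
\[\tau^{(t)}_{K',N}\le\bigl(\tau^{(t)}_{K',n}\bigr)^{n/N}\,t^{1-n/N}.\]
Therefore \eqref{star} and H\"older's inequality give
\[\tau^{(t)}_{K',N}(\ell)\,j_+^{n/N}+\tau^{(1-t)}_{K',N}(\ell)\,j_-^{n/N}\le1.\]
By \eqref{jac} and Jensen's inequality,
\[\rho_t(z)^{-\frac1N}\ge\EE_z\Bigl[\tau^{(1-t)}_{K',N}(\ell)\,\rho_0(\gamma(0))^{-\frac1N}+\tau^{(t)}_{K',N}(\ell)\,\rho_1(\gamma(1))^{-\frac1N}\Bigr].\]
Integration against $\mu_t$ yields \eqref{cd} with $K'$ in place of $K$.

By the globalization theorem \cite{CM,ZLi}, $X$ satisfies $\CD(K',n)$ for every $K'<K$.
The condition is closed in $K'$, so $X$ satisfies $\CD(K,n)$.
\qed

\section{Proof of part (b)}\label{sec:example}

Set $k(x,y)=x^2+\tfrac52xy+y^2$ and $f=k/100$.
Consider the domain
\[X=\{(x,y,z)\in\RR^3: |x|\le1,\ |y|\le1,\ z\ge f(x,y)\}\]
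with the $\ell^\infty$-distance.
Its Hausdorff measure is proportional to Lebesgue measure.
On the square we have $|f_x|+|f_y|<\tfrac1{10}$.
So the map $z\mapsto\max\{z,f\}$ is a short retraction of the prism $[-1,1]^2\times\RR$ onto $X$, and $X$ is geodesic.

The floor $z=f$ is concave along one diagonal, and this will violate the curvature-dimension condition.
On the other hand, it is convex on average over each half of a face of the unit ball, and this is enough for measure contraction.

\parit{First we show that $X$ satisfies $\MCP(0,3)$.}
Move the origin to a given point $o\in X$.
The floor becomes
\[z=\tilde f(x,y)=-\delta+ax+by+k(x,y)/100,\qquad\text{where }\delta\ge0.\]
Divide $X$ into six pyramids according to the coordinate of largest absolute value and its sign.
It is sufficient to construct, in each pyramid, injective maps $\Phi_t$ of the pyramid into itself with Jacobian at least $t^3$, such that $t\mapsto\Phi_t(p)$ is a geodesic path from $o$ to $p$.

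In the two $z$-pyramids the homotheties work, because the floor has slope less than $1$.
By the symmetries of $k$, it remains to treat the pyramid in which $x=r>0$ and $|y|,|z|\le r$.
Note that $r\le2$.
Over a point $(r,y)$, this pyramid is the interval $r-w\le z\le r$, where
\[w=\min\{2r,\ r-\tilde f(r,y)\}\ge\tfrac9{10}r.\]
The expression $E=w-r\,w_r-y\,w_y$ equals $0$ where $w=2r$, and equals $\delta+k(r,y)/100$ elsewhere.
Since $k(r,y)\ge-r^2/2$, we have $E\ge0$ if $r\le2\delta$.
If $r>2\delta$, then $w=r-\tilde f$ for all $y$.

Put $\theta=y/r$ and
\[U(\theta)=\tfrac1{12}\,\theta(1+\theta)(11+4\theta)\quad\text{for }\theta\le0,\qquad U(\theta)=0\quad\text{for }\theta\ge0.\]
Then $|U|\le|\theta|(1-|\theta|)$.
Also $U'\le k(1,\theta)$, since $U'=k(1,\theta)-\tfrac1{12}$ for $\theta<0$.
Define
\[v=\theta\quad\text{for }r\le2\delta,\qquad v=\theta+\frac{r^2\,U(\theta)}{100\,w}\quad\text{for }r>2\delta.\]
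We have $|v-\theta|\le|\theta|(1-|\theta|)$.
Thus $|v|\le1$, $v\theta\ge0$, and $v=\theta$ at $\theta=0,\pm1$.
The function $v$ is Lipschitz in $y$, locally uniformly in $r>0$.
Further, $w_r+(w\theta)_y=(2w-E)/r$.
Together with the bounds on $E$ and $U'$, this gives
\begin{equation}\label{flux}
w_r+(wv)_y\le2w/r.
\end{equation}

Use the coordinates $(r,y,\lambda)$, where $z=r-\lambda w$ and $\lambda\in[0,1]$.
The volume element is $w\,dr\,dy\,d\lambda$.
Starting from a point of the pyramid, follow the solution of $dy/dr=v$ in the direction of decreasing $r$, keeping $\lambda$ fixed.
Along this curve $|y|$ does not increase and $|y|\le r$, so the curve stays in the pyramid and ends at $o$.
Both $y$ and
\[z=(1-\lambda)\,r+\lambda\max\{-r,\tilde f\}\]
are $1$-Lipschitz functions of $r$ on it.
Hence the curve is a unit-speed geodesic.

Set $\Phi_t(r,y,\lambda)=(tr,y(tr),\lambda)$.
This map is injective.
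By \eqref{flux}, it multiplies the cross-sectional area $w\,dy\,d\lambda$ by at least $t^2$.
So its Jacobian is at least $t^3$, as required.

\parit{Now we show that the entropy is not convex.}
Return to the original coordinates.
Let $S$ be a small square centered at the origin of the $(x,y)$-plane, and let $p_0=(-\tfrac12,\tfrac12)$, $p_1=(\tfrac12,-\tfrac12)$.
For $i=0,1$, define a probability measure $\mu_i$ as follows: $(x,y)$ is uniformly distributed in $p_i+S$, and, given $(x,y)$, the coordinate $z$ is uniformly distributed in $[f(x,y),\,200+i]$.

Translate $(x,y)$ by $(1,-1)$ and match the vertical intervals affinely.
This plan moves every point by distance $1$.
In any plan, the mean displacements of $x$ and $y$ are $1$ and $-1$.
So, by Jensen's inequality, in every optimal plan almost every point is displaced by exactly $(1,-1)$ in $(x,y)$, and by at most $1$ in $z$.
Along the corresponding geodesics, $(x,y)$ moves linearly.
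Thus, for any Wasserstein midpoint $\mu_{1/2}$, the pair $(x,y)$ is uniformly distributed in $S$, and $f\le z\le200.5$.
It follows that
\begin{multline*}
2\Ent\mu_{1/2}-\Ent\mu_0-\Ent\mu_1\\
\ge\fint_S\log\frac{(200-f(p_0+p))\,(201-f(p_1+p))}{(200.5-f(p))^2}\,dp.
\end{multline*}
Since $f(0)=0$ and $f(p_0)=f(p_1)=-\tfrac1{800}$, at $p=0$ the numerator exceeds $40200.5$, while the denominator is $40200.25$.
So the right-hand side is positive if $S$ is small.

Therefore $X$ does not satisfy $\CD(0,\infty)$, and hence it does not satisfy $\CD(0,N)$ for any $N$.
\qed

\begin{thebibliography}{99}\small
\bibitem{BB} A. Bj\"orn, J. Bj\"orn, \emph{Nonlinear potential theory on metric spaces}, EMS, 2011.
\bibitem{cabre} X. Cabr\'e, Nondivergent elliptic equations on manifolds with nonnegative curvature, \emph{Comm. Pure Appl. Math.} 50 (1997).
\bibitem{CM} F. Cavalletti, E. Milman, The globalization theorem for the curvature-dimension condition, \emph{Invent. Math.} 226 (2021).
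\bibitem{FT} T. Fujioka, K. Tashiro, Busemann and MCP, arXiv:2602.05740.
\bibitem{gigli} N. Gigli, On the differential structure of metric measure spaces and applications, \emph{Mem. Amer. Math. Soc.} 236 (2015).
\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.
\bibitem{HY} B.-X. Han, L. Yin, Weak quadruple comparison and structure theory beyond Alexandrov geometry, arXiv:2606.22777.
\bibitem{juillet} N. Juillet, Geometric inequalities and generalized Ricci bounds in the Heisenberg group, \emph{Int. Math. Res. Not.} (2009).
\bibitem{kell} M. Kell, Sectional curvature-type conditions on metric spaces, \emph{J. Geom. Anal.} 29 (2019).
\bibitem{KR} C. Ketterer, T. Rajala, Failure of topological rigidity results for the measure contraction property, \emph{Potential Anal.} 42 (2015).
\bibitem{kirchheim} B. Kirchheim, Rectifiable metric spaces: local structure and regularity of the Hausdorff measure, \emph{Proc. Amer. Math. Soc.} 121 (1994).
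\bibitem{KS} K. Kuwae, T. Shioya, Laplacian comparison for Alexandrov spaces, arXiv:0709.0788.
\bibitem{SLi} S. Li, The measure contraction property and rectifiability, arXiv:2610.39083.
\bibitem{ZLi} Z. Li, The globalization theorem for $\CD(K,N)$ on locally finite spaces, \emph{Ann. Mat. Pura Appl.} 203 (2024).
\bibitem{LV} J. Lott, C. Villani, Ricci curvature for metric-measure spaces via optimal transport, \emph{Ann. of Math.} 169 (2009).
\bibitem{MMR} M. Magnabosco, A. Mondino, T. Rossi, On the rectifiability of $\CD(K,N)$ and $\MCP(K,N)$ spaces with unique tangents, arXiv:2505.01151.
\bibitem{ohta} S. Ohta, On the measure contraction property of metric measure spaces, \emph{Comment. Math. Helv.} 82 (2007).
\bibitem{ohta-finsler} S. Ohta, Finsler interpolation inequalities, \emph{Calc. Var. Partial Differential Equations} 36 (2009).
\bibitem{petrunin} A. Petrunin, Alexandrov meets Lott--Villani--Sturm, \emph{M\"unster J. Math.} 4 (2011).
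\bibitem{rajala} T. Rajala, Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm, \emph{J. Funct. Anal.} 263 (2012).
\bibitem{rajala-local} T. Rajala, Failure of the local-to-global property for $\CD(K,N)$ spaces, \emph{Ann. Sc. Norm. Super. Pisa} 16 (2016).
\bibitem{RS} T. Rajala, K.-T. Sturm, Non-branching geodesics and optimal maps in strong $\CD(K,\infty)$-spaces, \emph{Calc. Var. Partial Differential Equations} 50 (2014).
\bibitem{stam} A. J. Stam, Some inequalities satisfied by the quantities of information of Fisher and Shannon, \emph{Information and Control} 2 (1959).
\bibitem{sturm} K.-T. Sturm, On the geometry of metric measure spaces II, \emph{Acta Math.} 196 (2006).
\bibitem{villani} C. Villani, \emph{Optimal transport, old and new}, Springer, 2009.
\bibitem{WZ} Y. Wang, X. Zhang, An Alexandroff--Bakelman--Pucci estimate on Riemannian manifolds, \emph{Adv. Math.} 232 (2013).
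\bibitem{ZZ} H.-C. Zhang, X.-P. Zhu, Ricci curvature on Alexandrov spaces and rigidity theorems, \emph{Comm. Anal. Geom.} 18 (2010).
\end{thebibliography}

\end{document}
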